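\documentclass[11pt]{amsart}
\usepackage[margin=90pt]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
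\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Coxeter Groups and Hilbert Schemes of Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cluster for a finite group is a stable finite subscheme whose coordinate ring is the regular representation. We study the Hilbert scheme $\Hilb^W(\hh\oplus\hh)$ of all clusters for a finite Coxeter group $W$ acting on two copies of its reflection representation. For the symmetric group, Haiman described the component which contains the free orbits in terms of the Hilbert scheme of points in the plane. We prove that this component is the entire scheme: there are no other components and no nilpotents. We also prove that this property characterizes type $A$. More precisely, $\Hilb^W(\hh\oplus\hh)$ is smooth if and only if it is integral if and only if $W$ is a product of symmetric groups, and it is reducible for every other Weyl group. The main tools are apolarity and the variation of socles of limits of orbits.
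\end{abstract}

\maketitle

\section{Introduction}

A cluster for a finite group $G\subseteq\GL(V)$ is a $G$-stable finite subscheme of $V$ whose coordinate ring is the regular representation of $G$. Free orbits are the simplest examples. Clusters are parametrized by the $G$-Hilbert scheme $\Hilb^G(V)$ of Ito and Nakamura \cite{IN96,Nak01}, and the closure of the set of free orbits is its \emph{main component}. For subgroups of $\SL_2(\CC)$ and $\SL_3(\CC)$ the $G$-Hilbert scheme is smooth and irreducible, and it is a crepant resolution of $V/G$ \cite{IN96,BKR01}. On the other hand, it can be reducible already for abelian subgroups of $\GL_3(\CC)$ \cite{CMT07}.

In higher dimensions the best known example is the action of $S_n$ on $(\CC^2)^n$. Together with the $n!$ conjecture of \cite{GH93}, Haiman proved that the main component of $\Hilb^{S_n}((\CC^2)^n)$ is the Hilbert scheme $H_n$ of $n$ points in the plane \cite[Section~5.1]{Hai01}. This theorem, like the derived McKay correspondence of \cite{BKR01} in dimension greater than three, concerns the main component only. To our knowledge, it was not known whether the scheme of \emph{all} $S_n$-clusters has further components or nilpotents.

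The purpose of this article is to answer this question and its analog for every finite Coxeter group. We prove that
\[
\Hilb^{S_n}((\CC^2)^n)\cong H_n
\]
as schemes (Theorem~\ref{thm:typeA}). Thus every $S_n$-stable ideal in two sets of variables whose quotient is the regular representation is a limit of ideals of free orbits. In particular, the Garsia--Haiman rings are the only bigraded quotients of this kind (Corollary~\ref{cor:GH}).

For a finite Coxeter group $W$ with complexified reflection representation $\hh$, we then show that type $A$ is the only case in which this happens. The scheme $\Hilb^W(\hh\oplus\hh)$ is smooth if and only if it is integral if and only if all irreducible factors of $W$ have type $A$. For Weyl groups these conditions are also equivalent to irreducibility (Theorem~\ref{thm:classification}). Three explicit obstructions account for all other cases. The dihedral groups of order $2m$ have an additional component for even $m\geq4$ and nilpotents for odd $m\geq5$. In type $D_4$, where the main component has dimension $8$, there is a ten-dimensional Grassmannian of clusters.

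The closest earlier results outside type $A$ concern crepant resolutions. Among irreducible Weyl groups, $(\hh\oplus\hh)/W$ has such a resolution only in types $A$, $B$ and $C$ \cite{GK04,Gor03}; for the last two types see \cite{Wan99} and \cite[Section~7.2]{Hai03}. These results do not decide whether the $G$-Hilbert scheme is smooth or irreducible. For instance, for $G=\{\pm1\}$ acting on $\CC^4$ it is both, although $\CC^4/G$ has no crepant resolution.

Section~\ref{sec:prelim} contains the general facts on clusters that we need. Section~\ref{sec:typeA} treats the symmetric group, with Haiman's theorem as its essential input. The classification is proved in Section~\ref{sec:classification}, and Section~\ref{sec:conclusion} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hilbert schemes of clusters}
All schemes are over $\CC$. Let $G\subseteq\GL(V)$ be a finite group, let $P=\CC[V]$, and let $\mm\subseteq P$ be the ideal of the origin.

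\begin{definition}
Let $B$ be a $\CC$-algebra. A \emph{$G$-cluster over $B$} is a quotient $R$ of $B\otimes_\CC P$ by a $G$-stable ideal such that $R$ is a finite locally free $B$-module all of whose fibers are the regular representation of $G$.
\end{definition}

For $B=\CC$ we use the word cluster also for the corresponding subscheme and its ideal. The functor of clusters is represented by a quasi-projective scheme $\Hilb^G(V)$, whose tangent space at an ideal $I\subseteq P$ is
\begin{equation}\label{eq:tangent}
T_{[I]}\Hilb^G(V)\cong\Hom_P^G(I,P/I),
\end{equation}
see \cite[Proposition~3.5]{Bri13}. If $R$ is a cluster over $B$, then the image of any idempotent of $\CC[G]$ is a direct summand of $R$ and hence locally free. In particular, $R^G=B$.

The reduced clusters are exactly the free orbits. They form an irreducible open subset of dimension $\dim V$. Its closure, with the reduced structure, is the main component, and the clusters on it are called \emph{smoothable}. As in \cite{Iar72}, other components can be detected by counting dimensions.

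\begin{lemma}\label{lem:family}
Let $F$ be an irreducible variety with $\dim F\geq\dim V$, and let $F\to\Hilb^G(V)$ be a morphism with finite fibers whose image consists of non-reduced clusters. Then $\Hilb^G(V)$ is reducible, and it is singular at every smoothable cluster in the image of $F$.
\end{lemma}

\begin{proof}
The non-reduced clusters form a proper closed subset of the main component, which has dimension less than $\dim V$. So the image of $F$ lies in a different irreducible component. A smoothable cluster in the image then lies on two components.
\end{proof}

\subsection{Limits of orbits}\label{subsec:limits}
Let $v\in V$ have trivial stabilizer. We write $I_v\coloneqq\gr I(Gv)$ for the ideal spanned by the top degree parts of the polynomials vanishing on the orbit $Gv$. It is the limit of the ideals of the orbits of $tv$ for $t\to0$, so it is a smoothable cluster supported at the origin. The ring $P/I_v$ is the associated graded ring of $\CC[Gv]$ for the filtration by the images of the spaces $P_{\leq k}$.

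\subsection{Products and stabilizers}

\begin{lemma}\label{lem:product}
For finite groups $G_i\subseteq\GL(V_i)$, $i=1,2$, we have
\[
\Hilb^{G_1\times G_2}(V_1\oplus V_2)\cong\Hilb^{G_1}(V_1)\times\Hilb^{G_2}(V_2).
\]
If $G_2$ is trivial, the second factor is $V_2$.
\end{lemma}

\begin{proof}
Let $R$ be a $(G_1\times G_2)$-cluster over $B$. Then $R_1\coloneqq R^{G_2}$ is the image of $B\otimes\CC[V_1]\otimes\CC[V_2]^{G_2}$. The last tensor factor maps into $R^{G_1\times G_2}=B$. Hence $R_1$ is a quotient of $B\otimes\CC[V_1]$, and so it is a $G_1$-cluster over $B$. In the same way, $R_2\coloneqq R^{G_1}$ is a $G_2$-cluster. The multiplication map $R_1\otimes_BR_2\to R$ is a surjection of locally free modules of equal rank, hence an isomorphism. Thus $R\mapsto(R_1,R_2)$ is inverse to the tensor product.
\end{proof}

Let now $H\subseteq G$ be the stabilizer of some point, and write $V=V^H\oplus V'$ as an $H$-module. The points with stabilizer exactly $H$ form a dense open subset $U\subseteq V^H$. For $u\in U$ and an $H$-cluster $Y\subseteq V'$ supported at the origin, put
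\[
Z(u,Y)\coloneqq\bigsqcup_{g\in G/H}g(u+Y).
\]
Its coordinate ring is induced from the regular representation of $H$, so it is a $G$-cluster.

\begin{lemma}\label{lem:stabilizer}
Let $k=\dim V^H$.
\begin{enumerate}
\item The completed local ring of $\Hilb^G(V)$ at $Z(u,Y)$ is a power series ring in $k$ variables over the completed local ring of $\Hilb^H(V')$ at $Y$.
\item If $Y$ is smoothable, then so is $Z(u,Y)$.
\item Suppose that $H\neq1$ and that $\Hilb^H(V')$ contains an irreducible subvariety $F$ of dimension at least $\dim V'$ consisting of clusters supported at the origin. Then $\Hilb^G(V)$ is reducible.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a complete local base, a deformation of $Z(u,Y)$ is the disjoint union of deformations of its connected components. If it is $G$-stable, it is determined by the deformation of $u+Y$, which can be any $H$-stable deformation in $V$. Since $\Hilb^H(V)\cong\Hilb^H(V')\times V^H$ by Lemma~\ref{lem:product}, this gives (1). Applying the same observation to a deformation of $Y$ over $\CC[[t]]$ with reduced generic fiber gives (2).

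For (3), consider the morphism $U\times F\to\Hilb^G(V)$, $(u,Y)\mapsto Z(u,Y)$. Its fibers are finite, because $u$ lies in the support of $Z(u,Y)$ and the component at $u$ determines $Y$. Now apply Lemma~\ref{lem:family}.
\end{proof}

\section{$S_n$-Clusters and the Hilbert Scheme of the Plane}\label{sec:typeA}

\subsection{The isospectral Hilbert scheme}
In this section $P=\CC[x_1,y_1,\ldots,x_n,y_n]$, with $S_n$ permuting the pairs $(x_i,y_i)$, and
\[
e\coloneqq\frac1{n!}\sum_{g\in S_n}\sgn(g)\,g
\]
is the sign idempotent. The Hilbert scheme $H_n$ of $n$ points in $\CC^2$ is smooth and irreducible of dimension $2n$ \cite{Fog68}. The \emph{isospectral Hilbert scheme} $X_n$ is the reduced fiber product of $H_n$ and $(\CC^2)^n$ over $(\CC^2)^n/S_n$. Let $\cP$ be the pushforward of $\cO_{X_n}$ to $H_n$. We use the $n!$ theorem in the following form.

\begin{theorem}[{\cite[Section~3, in particular 3.7]{Hai01}}]\label{thm:Haiman}
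The sheaf $\cP$ is locally free of rank $n!$, and its fibers are the regular representation of $S_n$. Moreover, the pairing
\[
\cP\otimes\cP\longrightarrow e\cP,\qquad f\otimes g\mapsto e(fg),
\]
with values in the line bundle $e\cP$, is perfect.
\end{theorem}

By the first statement, $X_n$ is a family of clusters and defines a morphism
\[
\psi\colon H_n\longrightarrow\Hilb^{S_n}((\CC^2)^n).
\]

\begin{theorem}\label{thm:typeA}
The morphism $\psi$ is an isomorphism. In particular, $\Hilb^{S_n}((\CC^2)^n)$ is smooth and irreducible, and every $S_n$-cluster in $(\CC^2)^n$ is smoothable.
\end{theorem}

Before turning to the proof we record a consequence. For a partition $\mu$ of $n$ whose diagram has the cells $(a_1,b_1),\ldots,(a_n,b_n)\in\ZZ_{\geq0}^2$, let $\Delta_\mu=\det(x_i^{a_j}y_i^{b_j})_{i,j}$. The \emph{Garsia--Haiman ideal} of $\mu$ consists of the polynomials which annihilate $\Delta_\mu$ when they act as differential operators \cite{GH93}. It is the image under $\psi$ of the monomial ideal of $\CC[x,y]$ with standard monomials $x^{a_j}y^{b_j}$ \cite[Section~3.7]{Hai01}.

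\begin{corollary}\label{cor:GH}
Let $I\subseteq P$ be an $S_n$-stable ideal which is homogeneous in the $x_i$ and in the $y_i$ separately. If $P/I$ is the regular representation, then $I$ is the Garsia--Haiman ideal of a unique partition of $n$.
\end{corollary}

\begin{proof}
The isomorphism $\psi$ is equivariant for the torus $(\CC^\ast)^2$ which scales the two coordinates of the plane. The fixed points of this torus on $H_n$ are the monomial ideals.
\end{proof}

\subsection{Recovering a cluster from its image in the plane}
The inverse of $\psi$ is given by taking invariants under the subgroup $S_{n-1}$ fixing $n$. On the main component this construction is due to Haiman \cite[Section~5.1]{Hai01}. We give the argument over an arbitrary base since this is the generality we need.

\begin{lemma}\label{lem:projection}
Let $R$ be an $S_n$-cluster over $B$. Then $A\coloneqq R^{S_{n-1}}$ is locally free of rank $n$ and is generated as a $B$-algebra by $x_n$ and $y_n$. The assignment $R\mapsto A$ defines a morphism
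\[
\varphi\colon\Hilb^{S_n}((\CC^2)^n)\longrightarrow H_n
\]
with $\varphi\circ\psi=\mathrm{id}$.
\end{lemma}

\begin{proof}
The module $A$ is a direct summand of $R$, its formation commutes with base change, and its fibers have dimension $[S_n:S_{n-1}]=n$. It is the image of $B\otimes P^{S_{n-1}}$. By Weyl's theorem on multisymmetric polynomials \cite[Section~II.3]{Wey39}, the algebra $P^{S_{n-1}}$ is generated by $x_n$, $y_n$ and the power sums
\[
\sum_{i=1}^{n-1}x_i^ay_i^b=\sum_{i=1}^{n}x_i^ay_i^b-x_n^ay_n^b .
\]
The sum on the right maps into $R^{S_n}=B$. So $A=B[x,y]/J$ for an ideal $J$, where $x,y$ map to $x_n,y_n$, and this defines $\varphi$. The composition $\varphi\circ\psi$ is the identity on the dense set of reduced subschemes. Since $H_n$ is reduced and separated, it is the identity.
\end{proof}

It remains to see that a cluster is determined by $J$. For this we show that its ideal is contained in the ideal apolar to the sign representation and then compare ranks. An argument of the same form is used for Tanisaki ideals in one set of variables in \cite[Section~3.2]{DK24}.

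\begin{proof}[Proof of Theorem~\ref{thm:typeA}]
Let $R$ be an $S_n$-cluster over a $\CC$-algebra $B$, let $A=B[x,y]/J$ be its image under $\varphi$, and let $R'$ be the image of $A$ under $\psi$. By Lemma~\ref{lem:projection} it is enough to prove that $R=R'$ as quotients of $B\otimes P$.

For $f\in J$ the element $f(x_n,y_n)$ vanishes in $R$, and by symmetry so does $f(x_i,y_i)$ for every $i$. Hence $R$ is a quotient of the $n$-th tensor power $A^{\otimes n}$ over $B$. Since $\varphi(R')=A$, the same holds for $R'$. Write
\[
R=A^{\otimes n}/K,\qquad R'=A^{\otimes n}/K'.
\]
As $A$ is locally free of rank $n$, the module $eA^{\otimes n}\cong\bigwedge^nA$ is locally free of rank one. So is $eR$, because the sign representation occurs once in the regular representation. The surjection $eA^{\otimes n}\to eR$ is therefore an isomorphism, that is,
\[
eK=0 .
\]
Let $f\in K$. For every $g\in A^{\otimes n}$ we have $fg\in K$ and hence $e(fg)=0$. Thus the image of $f$ in $R'$ is orthogonal to all of $R'$ under the pairing $R'\otimes_BR'\to eR'$. This pairing is a base change of the one in Theorem~\ref{thm:Haiman}, so it is perfect, and $f\in K'$.

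We obtain a surjection $R\to R'$ of locally free $B$-modules of rank $n!$. It is an isomorphism, so $K=K'$.
\end{proof}

\section{Classification for Finite Coxeter Groups}\label{sec:classification}

Let $W$ be a finite Coxeter group and let $\hh$ be its complexified reflection representation. In this section $V=\hh\oplus\hh$, and we abbreviate $\HH_W\coloneqq\Hilb^W(V)$.

\begin{theorem}\label{thm:classification}
The following are equivalent.
\begin{enumerate}
\item Every irreducible factor of $W$ has type $A$.
\item $\HH_W$ is smooth.
\item $\HH_W$ is smooth at every point of the main component.
\item $\HH_W$ is reduced and irreducible.
\end{enumerate}
If $W$ is a Weyl group, they are also equivalent to the irreducibility of $\HH_W$.
\end{theorem}

We first treat the minimal cases $I_2(m)$ with $m\geq4$ and $D_4$. The proof of the theorem follows in Subsection~\ref{subsec:proof}.

\subsection{Dihedral groups}
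Let $W$ be of type $I_2(m)$, so $|W|=2m$, and let $\zeta=e^{2\pi i/m}$. We can write $P=\CC[z_1,z_2,w_1,w_2]$ in such a way that a generating rotation acts by $z_a\mapsto\zeta z_a$, $w_a\mapsto\zeta^{-1}w_a$, and a reflection $s$ exchanges $z_a$ and $w_a$ for $a=1,2$. A vector has \emph{weight} $k\in\ZZ/m$ if the rotation multiplies it by $\zeta^k$. A $W$-module is regular if and only if every weight space has dimension $2$, and $s$ has both eigenvalues $\pm1$ on the weight spaces with $2k=0$.

Let
\[
Q\coloneqq(z_1w_1,\ z_2w_2,\ z_1w_2+z_2w_1),\qquad\delta\coloneqq z_1w_2-z_2w_1 .
\]
The generators of $Q$ are invariant, while $\delta$ has weight $0$ and $s\delta=-\delta$. The products of the generators with $z_1$ and $z_2$ span all six monomials $z_az_bw_c$, and similarly with $z$ and $w$ exchanged. So $Q$ contains every monomial of degree at least $3$ which involves both some $z_a$ and some $w_b$, and
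\begin{equation}\label{eq:PQ}
P/Q=\CC\oplus\CC\delta\oplus\bigoplus_{k\geq1}\bigl(\CC[z]_k\oplus\CC[w]_k\bigr).
\end{equation}

Let $v$ be the point with $z=(1,0)$ and $w=(0,1)$. Its orbit consists of the $2m$ points
\[
z=(\zeta^j,0),\ w=(0,\zeta^{-j})\qquad\text{and}\qquad z=(0,\zeta^j),\ w=(\zeta^{-j},0).
\]
The following polynomials vanish on it, where $0<k<m$:
\begin{equation}\label{eq:orbit}
z_1w_1,\quad z_2w_2,\quad z_1w_2+z_2w_1-1,\quad z_1z_2,\quad w_1w_2,\quad z_1^k-w_2^{m-k},\quad z_2^k-w_1^{m-k}.
\end{equation}

\begin{proposition}\label{prop:even}
Let $m=2r$ with $r\geq2$. Then $\HH_W$ contains an irreducible four-dimensional variety of clusters supported at the origin which passes through $I_v$. In particular, $\HH_W$ is reducible and singular at $I_v$.
\end{proposition}

\begin{proof}
For non-zero linear functionals $\alpha,\beta$ on the space of binary forms of degree $r$, set
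\[
L_{\alpha,\beta}\coloneqq\{f(z)+f(w):\alpha(f)=0\}+\{f(z)-f(w):\beta(f)=0\}\subseteq P_r .
\]
This space is $W$-stable, since the rotation acts on it by $-1$.

If $r=2$, consider the ideals
\[
Q+(L_{\alpha,\beta})+\mm^3,\qquad([\alpha],[\beta])\in F\coloneqq\PP^2\times\PP^2 .
\]
If $r\geq3$, consider the ideals
\[
Q+(q(z),q(w))+(L_{\alpha,\beta})+\mm^{r+1},
\]
where $q$ is a non-zero binary quadratic form and $\alpha,\beta$ vanish on the multiples of $q$. Since $(\CC[z]/q)_r$ has dimension $2$, the triples $([q],[\alpha],[\beta])$ form a $\PP^1\times\PP^1$-bundle $F$ over $\PP^2$.

In both cases \eqref{eq:PQ} describes the quotient ring. In weight $0$ it has the basis $1,\delta$. For $1\leq k<r$ the weight spaces for $k$ and $-k$ have dimension $2$. In weight $r$ there is one eigenvector of $s$ for each sign. So the quotient is the regular representation. The graded pieces of these ideals form vector bundles over $F$, and the ideal determines the parameters. Hence we obtain an injective morphism $F\to\HH_W$ from an irreducible projective variety of dimension $4$.

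By \eqref{eq:orbit} with $k=r$, the ideal $I_v$ contains $Q$, the quadrics $z_1z_2$ and $w_1w_2$, and the forms
\[
(z_1^r-z_2^r)+(w_1^r-w_2^r),\qquad(z_1^r+z_2^r)-(w_1^r+w_2^r).
\]
Taking $k=r+1$ and using $s$, we see that it also contains all $z_a^{r+1}$ and $w_a^{r+1}$, and hence $\mm^{r+1}$. So $I_v$ contains a member of our family, and the two are equal because both have colength $2m$. The last claim follows from Lemma~\ref{lem:family}.
\end{proof}

\begin{proposition}\label{prop:odd}
Let $m=2r+1$ with $r\geq2$. Then $\HH_W$ is not reduced at $I_v$.
\end{proposition}

\begin{proof}
By \eqref{eq:orbit}, the ideal $I_v$ contains
\begin{equation}\label{eq:oddIdeal}
Q+(z_1z_2,\ w_1w_2)+(z_1^{r+1},\ z_2^{r+1},\ w_1^{r+1},\ w_2^{r+1}).
\end{equation}
By \eqref{eq:PQ}, the quotient by \eqref{eq:oddIdeal} has the basis
\begin{equation}\label{eq:basis}
1,\qquad\delta,\qquad z_a^k,\quad w_a^k\qquad(a=1,2,\ 1\leq k\leq r)
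\end{equation}
of cardinality $2m$. So \eqref{eq:oddIdeal} equals $I_v$.

We first pass to a slice. The group $\GL_2$ acts on $V=\hh\otimes\CC^2$ and commutes with $W$, so it acts on $\HH_W$. Let $\Omega\subseteq\HH_W$ be the open subscheme where $\CC[z]_2$ maps onto the weight $2$ space of the cluster and the kernel is spanned by a quadratic form with distinct roots. It contains $I_v$ because $r\geq2$. Taking the kernel gives an equivariant morphism from $\Omega$ to the open $\GL_2$-orbit $O\subseteq\PP(\CC[z]_2)$. Let $Y$ be its scheme-theoretic fiber over $[z_1z_2]$. The action map $\GL_2\times Y\to\Omega$ is a base change of the orbit map $\GL_2\to O$, hence smooth. It therefore suffices to prove that the local ring $B$ of $Y$ at $I_v$ is not reduced.

Let $R$ be the universal cluster over $B$. It is free with basis \eqref{eq:basis}, and $z_1z_2=w_1w_2=0$ in $R$. The invariant $z_1w_1$ equals some $c\in B$. From $cz_2=z_1z_2w_1=0$ we get $c=0$. Since $z_1^{r+1}$ has weight $-r$, there are $\lambda,\nu\in B$ with
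\[
z_1^{r+1}=\lambda w_1^r+\nu w_2^r,\qquad w_1^{r+1}=\lambda z_1^r+\nu z_2^r,
\]
the second equation being the image of the first under $s$. Multiplying the first equation by $w_1$ gives
\[
0=\lambda w_1^{r+1}=\lambda^2z_1^r+\lambda\nu z_2^r .
\]
Hence $\lambda^2=0$.

To see that $\lambda\neq0$, let $c_1(f)$ and $c_2(f)$ be the coefficients of $z_1^{r+1}$ and $w_1^{r+1}$ in a polynomial $f$, and define
\[
\tau\colon I_v\longrightarrow P/I_v,\qquad\tau(f)=c_1(f)\,w_1^r+c_2(f)\,z_1^r .
\]
By \eqref{eq:oddIdeal}, every $f\in I_v$ vanishes to order at least $r+1$ at the origin of each coordinate axis. So $c_i(gf)=g(0)c_i(f)$ for $f\in I_v$ and $g\in P$. Since $r\geq2$, the classes of $w_1^r$ and $z_1^r$ are annihilated by $\mm$. Thus $\tau$ is $P$-linear. It preserves weights and commutes with $s$, so it is a tangent vector by \eqref{eq:tangent}. In the corresponding cluster over $\CC[\epsilon]/(\epsilon^2)$ we have $z_1z_2=0$ and $z_1^{r+1}=\epsilon w_1^r$. This defines a homomorphism $B\to\CC[\epsilon]/(\epsilon^2)$ with $\lambda\mapsto\epsilon$.
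\end{proof}

\subsection{Type $D_4$}
Let $E=\CC^2$. The group $W=N\rtimes S_4$ of type $D_4$ acts on the points $(p_1,p_2,p_3,p_4)$ of $V=E^4$. Here $S_4$ permutes the $p_i$, and $N\cong(\ZZ/2)^3$ changes an even number of signs. Let $\chi$ be the character of $N$ which records the first sign. Its stabilizer in $S_4$ is the group $S_3$ permuting $2,3,4$. We extend $\chi$ to $N\rtimes S_3$ trivially on $S_3$, so that $\hh=\Ind_{N\rtimes S_3}^W\chi$.

We need two irreducible representations of $W$. The first is the two-dimensional Specht module $\theta=S^{(2,2)}$ of $S_4$, with $N$ acting trivially. The second is
\[
\sigma\coloneqq\Ind_{N\rtimes S_3}^W\bigl(\chi\otimes S^{(2,1)}\bigr),
\]
which has dimension $8$ and is irreducible by Clifford theory. Since $\theta$ restricts to $S^{(2,1)}$ on $S_3$, we have $\hh\otimes\theta\cong\sigma$. Now $P_1\cong\hh\oplus\hh$ and $\hh$ is self-dual. So for every finite-dimensional $W$-submodule $M\subseteq P$:
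\begin{enumerate}
\item[(a)] if $M$ is $\theta$-isotypic, then $P_1M$ is $\sigma$-isotypic;
\item[(b)] if $M$ does not contain $\sigma$, then $P_1M$ does not contain $\theta$.
\end{enumerate}

We consider the point
\[
v=(v_1,v_2,v_3,v_4)=\bigl((1,0),\,(0,1),\,(1,1),\,(0,0)\bigr).
\]
Its stabilizer is trivial, because the $v_i$ are distinct up to sign and only one of them is zero.

\begin{lemma}\label{lem:sigma}
The representation $\sigma$ does not occur in $(I_v)_3$, and it occurs in $P/I_v$ only in degree $3$.
\end{lemma}

\begin{proof}
The multiplicity of $\sigma$ in $P_k$ is the multiplicity of $S^{(2,1)}$ in the $\chi$-eigenspace of $N$ on $P_k$. This eigenspace is spanned by the monomials whose multidegree in $(p_1,\ldots,p_4)$ is congruent to $(1,0,0,0)$ or $(0,1,1,1)$ modulo $2$. For $k\leq3$ there are the following contributions. The group $S_3$ acts trivially in the multidegrees $(1,0,0,0)$ and $(3,0,0,0)$. The multidegrees $(1,2,0,0)$, $(1,0,2,0)$, $(1,0,0,2)$ together give $2\cdot3=6$ copies of the permutation representation $\CC^3$. The multidegree $(0,1,1,1)$ gives $(E^\ast)^{\otimes3}$, which contains $S^{(2,1)}$ twice. So $\sigma$ does not occur in $P_{\leq2}$ and has multiplicity $8$ in $P_3$.

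Its multiplicity in the regular representation $\CC[Wv]$ is also $8$. By Subsection~\ref{subsec:limits}, it thus suffices to show that no copy of $\sigma$ in $P_3$ vanishes on $Wv$.

Let $[\cdot,\cdot]$ be the determinant on $E$. Let $b\colon E\times E\to\CC$ be linear in the first and quadratic in the second argument, and let $\ell\in E^\ast$. Put
\[
T(p;p',p'')\coloneqq\ell(p')\,[p,p'']+\ell(p'')\,[p,p'],
\]
which is trilinear and symmetric in $p'$ and $p''$. For $\{j,k,l\}=\{2,3,4\}$ define
\[
f_j\coloneqq b(p_1,p_j)+T(p_j;p_k,p_l).
\]
These cubics lie in the $\chi$-eigenspace and are permuted by $S_3$. Their differences therefore define an element of $\Hom_{S_3}(S^{(2,1)},P_3^\chi)\cong\Hom_W(\sigma,P_3)$, depending linearly on $(b,\ell)$. We claim that if the differences vanish on $Wv$, then $b=0$ and $\ell=0$. Since the pairs $(b,\ell)$ form a space of dimension $6+2=8$, the claim shows both that every copy of $\sigma$ in $P_3$ arises in this way and that none of them vanishes on $Wv$.

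Evaluating at the permutations of $v$, we find that for each fixed $i$ the number
\[
b(v_i,v_j)+T(v_j;v_k,v_l),\qquad\{i,j,k,l\}=\{1,2,3,4\},
\]
does not depend on $j$. For $i\leq3$ the second summand is zero, as one of its arguments is $v_4=0$. Comparing with $j=4$ gives $b(v_i,v_j)=0$ for all distinct $i,j\leq3$. Any two of $v_1,v_2,v_3$ span $E$, so $b(\cdot,v_j)=0$ for $j=1,2,3$. A binary quadratic form with three pairwise independent zeros vanishes, hence $b=0$.

For $i=4$, write $\ell_1=\ell(v_1)$ and $\ell_2=\ell(v_2)$. Then the three numbers
\[
T(v_1;v_2,v_3)=\ell_1+2\ell_2,\qquad T(v_2;v_1,v_3)=-2\ell_1-\ell_2,\qquad T(v_3;v_1,v_2)=\ell_1-\ell_2
\]
are equal. This forces $\ell=0$.
\end{proof}

\begin{proposition}\label{prop:D4}
Let $W$ be of type $D_4$. There is an injective morphism $\Gr(5,7)\to\HH_W$ whose image consists of clusters supported at the origin and contains $I_v$. In particular, $\dim\HH_W\geq10$, and $\HH_W$ is reducible and singular at $I_v$.
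\end{proposition}

\begin{proof}
Write $I=I_v$. The ring $P/I$ is generated in degree one. By Lemma~\ref{lem:sigma} and (b), both of its copies of $\theta$ lie in degree $4$.

Next we compute the dimension of $M\coloneqq\Hom_W(\theta,P_4)=\Hom_{S_4}(S^{(2,2)},P_4^N)$. The multidegrees occurring in $P_4^N$ are the permutations of $(4,0,0,0)$, $(2,2,0,0)$ and $(1,1,1,1)$. The first type gives copies of the permutation representation $\CC^4$, which does not contain $S^{(2,2)}$. With $D=\Sym^2E^\ast$, the second type gives
\[
\Sym^2D\otimes\Ind_{S_2\times S_2}^{S_4}(\mathbf 1\boxtimes\mathbf 1)\ \oplus\ {\textstyle\bigwedge^2}D\otimes\Ind_{S_2\times S_2}^{S_4}(\sgn\boxtimes\mathbf 1).
\]
By the Pieri rule this contains $S^{(2,2)}$ with multiplicity $\dim\Sym^2D=6$. The third type gives $(E^\ast)^{\otimes4}$, which contains it once. So $\dim M=7$, and the $\theta$-isotypic part of $I_4$ is $\theta\otimes U_0$ for a five-dimensional subspace $U_0\subseteq M$.

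For any five-dimensional subspace $U\subseteq M$, let $I^U$ be the graded $W$-submodule of $P$ obtained from $I$ by replacing the summand $\theta\otimes U_0$ of $I_4$ with $\theta\otimes U$. To see that $I^U$ is an ideal, only two products need to be checked. First, $P_1I_3$ lies in $I_4$ and does not contain $\theta$, by Lemma~\ref{lem:sigma} and (b). So it lies in $I^U_4$. Second, $P_1(\theta\otimes U)$ is $\sigma$-isotypic by (a). It lies in $I_5$ because $(P/I)_5$ does not contain $\sigma$.

As $P/I^U\cong P/I$ as $W$-modules, $U\mapsto I^U$ is the required morphism. Since $\dim\Gr(5,7)=10$ and $\dim V=8$, Lemma~\ref{lem:family} applies.
\end{proof}

\subsection{The general case}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
For $W=S_n$ we have $(\CC^2)^n=V\oplus\CC^2$ with trivial action on the second summand. Lemma~\ref{lem:product} and Theorem~\ref{thm:typeA} give $\HH_{S_n}\times\CC^2\cong H_n$, so $\HH_{S_n}$ is smooth and irreducible. By Lemma~\ref{lem:product} again, (1) implies all the other conditions.

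Assume now that (1) fails. The Coxeter graph of a finite Coxeter group is a forest, and its components of type $A$ are the paths with all labels equal to $3$. So the graph of $W$ has an edge with a label $m\geq4$, or all labels are $3$ and some vertex has at least three neighbors. Accordingly, $W$ has a standard parabolic subgroup $H$ of type $I_2(m)$ with $m\geq4$, or of type $D_4$. This subgroup is the stabilizer of a point of $\hh$ \cite[Section~1.12]{Hum90}, hence of a point of $V$. In the decomposition $V=V^H\oplus V'$, the module $V'$ is the sum of two copies of the reflection representation of $H$. Thus $\Hilb^H(V')=\HH_H$.

By Propositions~\ref{prop:even}, \ref{prop:odd} and~\ref{prop:D4}, the scheme $\HH_H$ is singular at a smoothable cluster supported at the origin. By Lemma~\ref{lem:stabilizer}(1) and (2), $\HH_W$ is singular at a smoothable cluster. So (2) and (3) fail.

If $H$ has type $D_4$, or type $I_2(m)$ with $m$ even, then $\HH_W$ is reducible by Propositions~\ref{prop:even} and~\ref{prop:D4} and Lemma~\ref{lem:stabilizer}(3). This covers all Weyl groups, for which $m\in\{4,6\}$. If $H$ has type $I_2(m)$ with $m$ odd, then a completed local ring of $\HH_W$ is not reduced, by Proposition~\ref{prop:odd} and Lemma~\ref{lem:stabilizer}(1). Since $\HH_W$ is of finite type over $\CC$, it is not reduced. In either case (4) fails.
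\end{proof}

\begin{remark}
Theorem~\ref{thm:classification} also shows, without using \cite{GK04,Gor03}, that the main component $X$ is a crepant resolution of $V/W$ only under condition (1). Indeed, a crepant resolution of $V/W$ is symplectic, hence semismall \cite{Kal06}, so $\dim X\times_{V/W}X=\dim V$. By \cite[Theorem~1.1]{BKR01}, the universal cluster then induces an equivalence between the derived category of $X$ and the $W$-equivariant derived category of $V$. Therefore $\Hom_P^W(I,P/I)\cong\Ext^1_P(P/I,P/I)^W$ has dimension $\dim V$ for every $[I]\in X$, which gives condition (3).
\end{remark}

\section{Conclusion}\label{sec:conclusion}

\subsection{Components and singularities}
The singular points found in Section~\ref{sec:classification} come from nilpotents or from additional components. Our arguments therefore do not describe the main component itself.

\begin{question}
For which finite Coxeter groups $W$ is the main component of $\HH_W$ smooth, or at least normal?
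\end{question}

For the types $H_3$, $H_4$ and $I_2(m)$ with odd $m\geq5$ we have shown that $\HH_W$ is not reduced, but we have not decided whether it is irreducible.

\subsection{Other groups and more sets of variables}
Lemma~\ref{lem:stabilizer} applies to every finite group, so the following question reduces to the groups which are minimal with respect to passing to stabilizers.

\begin{question}
Let $W\subseteq\GL(\hh)$ be an irreducible complex reflection group of rank at least two. If $\Hilb^W(\hh\oplus\hh^\ast)$ is smooth, must $W$ be a symmetric group?
\end{question}

Finally, the construction of $\varphi$ in Lemma~\ref{lem:projection} works for any number $d$ of sets of variables. It gives a morphism from $\Hilb^{S_n}((\CC^d)^n)$ to the Hilbert scheme of $n$ points in $\CC^d$. Theorem~\ref{thm:Haiman}, however, is special to the plane.

\begin{question}
For which $d\geq3$ and $n$ is $\Hilb^{S_n}((\CC^d)^n)$ irreducible? Which finite subschemes of $\CC^d$ lie in the image of $\varphi$?
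\end{question}

\begin{thebibliography}{BKR01}

\bibitem[BKR01]{BKR01}
Tom Bridgeland, Alastair King, and Miles Reid.
\newblock The {M}c{K}ay correspondence as an equivalence of derived categories.
\newblock {\em J. Amer. Math. Soc.}, 14(3):535--554, 2001.

\bibitem[Bri13]{Bri13}
Michel Brion.
\newblock Invariant {H}ilbert schemes.
\newblock In {\em Handbook of moduli, Vol.~I}, volume~24 of {\em Adv. Lect. Math.}, pages 64--117. Int. Press, 2013.

\bibitem[CMT07]{CMT07}
Alastair Craw, Diane Maclagan, and Rekha~R. Thomas.
\newblock Moduli of {M}c{K}ay quiver representations {II}: {G}r\"obner basis techniques.
\newblock {\em J. Algebra}, 316(2):514--535, 2007.

\bibitem[DK24]{DK24}
Sebastian Debus and Andreas Kretschmer.
\newblock Symmetric ideals and invariant {H}ilbert schemes.
\newblock arXiv preprint, April 2024.

\bibitem[Fog68]{Fog68}
John Fogarty.
\newblock Algebraic families on an algebraic surface.
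\newblock {\em Amer. J. Math.}, 90:511--521, 1968.

\bibitem[GH93]{GH93}
Adriano~M. Garsia and Mark Haiman.
\newblock A graded representation model for {M}acdonald's polynomials.
\newblock {\em Proc. Natl. Acad. Sci. USA}, 90(8):3607--3610, 1993.

\bibitem[GK04]{GK04}
Victor Ginzburg and Dmitry Kaledin.
\newblock Poisson deformations of symplectic quotient singularities.
\newblock {\em Adv. Math.}, 186(1):1--57, 2004.

\bibitem[Gor03]{Gor03}
Iain Gordon.
\newblock Baby {V}erma modules for rational {C}herednik algebras.
\newblock {\em Bull. London Math. Soc.}, 35(3):321--336, 2003.

\bibitem[Hai01]{Hai01}
Mark Haiman.
\newblock Hilbert schemes, polygraphs and the {M}acdonald positivity conjecture.
\newblock {\em J. Amer. Math. Soc.}, 14(4):941--1006, 2001.

\bibitem[Hai03]{Hai03}
Mark Haiman.
\newblock Combinatorics, symmetric functions, and {H}ilbert schemes.
\newblock In {\em Current developments in mathematics, 2002}, pages 39--111. Int. Press, 2003.

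\bibitem[Hum90]{Hum90}
James~E. Humphreys.
\newblock {\em Reflection groups and {C}oxeter groups}.
\newblock Cambridge University Press, 1990.

\bibitem[Iar72]{Iar72}
Anthony Iarrobino.
\newblock Reducibility of the families of $0$-dimensional schemes on a variety.
\newblock {\em Invent. Math.}, 15:72--77, 1972.

\bibitem[IN96]{IN96}
Yukari Ito and Iku Nakamura.
\newblock Mc{K}ay correspondence and {H}ilbert schemes.
\newblock {\em Proc. Japan Acad. Ser. A Math. Sci.}, 72(7):135--138, 1996.

\bibitem[Kal06]{Kal06}
Dmitry Kaledin.
\newblock Symplectic singularities from the {P}oisson point of view.
\newblock {\em J. Reine Angew. Math.}, 600:135--156, 2006.

\bibitem[Nak01]{Nak01}
Iku Nakamura.
\newblock Hilbert schemes of abelian group orbits.
\newblock {\em J. Algebraic Geom.}, 10(4):757--779, 2001.

\bibitem[Wan99]{Wan99}
Weiqiang Wang.
\newblock Hilbert schemes, wreath products, and the {M}c{K}ay correspondence.
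\newblock arXiv:math/9912104, 1999.

\bibitem[Wey39]{Wey39}
Hermann Weyl.
\newblock {\em The classical groups. {T}heir invariants and representations}.
\newblock Princeton University Press, 1939.

\end{thebibliography}
\end{document}
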